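\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbra}[1]{[\![#1]\!]}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\title{On the primeness of completed group algebras\\ of virtually torsion-free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic $p>0$. We prove that the completed group algebra $k\bbra G$ of every torsion-free pro-$p$ group $G$ is a prime ring. More generally, suppose that a profinite group $G$ has an open torsion-free pro-$p$ subgroup. We show that $k\bbra G$ is prime exactly when $G$ has no nontrivial finite normal subgroup, and semiprime exactly when $G$ has no finite normal subgroup of order divisible by $p$. This was known for compact $p$-adic analytic groups. We assume no finiteness property of $G$, not even finite generation.
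\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main results}

Fix a prime $p$ and a field $k$ of characteristic $p$. The completed group algebra of a profinite group $G$ is
\[
k\bbra G:=\varprojlim_U k[G/U],
\]
with $U$ ranging over the open normal subgroups of $G$. Recall that a nonzero ring is \emph{prime} if a product of two nonzero two-sided ideals is never zero, and \emph{semiprime} if it has no nonzero nilpotent two-sided ideal.

For the ordinary group algebra $k[\Gamma]$ of an abstract group $\Gamma$, both properties have been understood since the 1960s. Connell \cite{Con} proved that $k[\Gamma]$ is prime if and only if $\Gamma$ has no nontrivial finite normal subgroup. Passman \cite{Pas62} proved that $k[\Gamma]$ is semiprime if and only if $\Gamma$ has no finite normal subgroup of order divisible by $p$. Their proofs depend on the finiteness of the support of an element of $k[\Gamma]$, so they do not apply to $k\bbra G$.

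The known results on $k\bbra G$ come mostly from the theory of $p$-adic analytic groups. Lazard \cite{Laz} showed that $\F_p\bbra G$ is a domain when $G$ is $p$-valued of finite rank, by computing an associated graded ring. Neumann \cite{Neu} showed that $\Z_p\bbra G$ is a domain for every torsion-free analytic pro-$p$ group. Ardakov and Brown \cite[Thms.~A, B]{AB07} then established the exact analogues of the theorems of Connell and Passman for compact $p$-adic analytic groups and finite $k$ (see also the survey \cite{AB06}). Beyond the analytic case, $k\bbra G$ is known to be a domain for particular classes of groups, such as inverse limits of torsion-free analytic groups; see \cite{JS} for the zero divisor problem for pro-$p$ groups. For a general torsion-free pro-$p$ group there is no known filtration with an integral graded ring, and $k\bbra G$ is usually not noetherian. To our knowledge it was not known that $k\bbra G$ is prime, or even semiprime, already for groups of finite cohomological dimension.

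Our first result answers this question.

\begin{thm}[Corollary~\ref{cor:tf}]\label{thm:A}
If $G$ is a torsion-free pro-$p$ group, then $k\bbra G$ is prime. Moreover, it has no nonzero left or right ideal consisting of nilpotent elements.
\end{thm}

Our main result extends the theorems of Ardakov and Brown to all finite extensions of such groups.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:B}
Let $G$ be a profinite group having an open subgroup which is pro-$p$ and torsion-free.
\begin{enumerate}
\item[(i)] $k\bbra G$ is prime if and only if $G$ has no nontrivial finite normal subgroup.
\item[(ii)] $k\bbra G$ is semiprime if and only if $G$ has no finite normal subgroup of order divisible by $p$.
\end{enumerate}
\end{thm}

The hypothesis holds for every virtually pro-$p$ group of finite virtual cohomological dimension. This includes the compact $p$-adic analytic groups, for which we obtain a new proof. Part (i) remains true with coefficients in $\Z_p$ (Corollary~\ref{cor:O}).

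We also obtain some information when every open subgroup has torsion. We write $C_G(g)$ for the centralizer of $g$ in $G$.

\begin{thm}[Theorem~\ref{thm:sp} and Corollary~\ref{cor:tf}]\label{thm:C}
Let $G$ be any pro-$p$ group.
\begin{enumerate}
\item[(i)] $k\bbra G$ is prime if and only if it is semiprime.
\item[(ii)] Suppose that there is $g\in G$ such that $C_G(g)$ is torsion-free and equal to $C_G(g^{p^r})$ for all $r\ge 0$. Then $k\bbra G$ is prime.
\end{enumerate}
\end{thm}

We do not prove Theorem~\ref{thm:B} for arbitrary pro-$p$ groups. By the above, a counterexample would have elements of order $p$ accumulating at the identity, and its completed group algebra would contain a nonzero ideal of square zero. We make no claim about zero divisors.

\subsection{Sketch proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

The argument has three parts.

\begin{enumerate}
\item[(a)] If $G$ is torsion-free and pro-$p$, then $k\bbra G$ has no nil ideals.
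\item[(b)] If $G$ is pro-$p$ and $k\bbra G$ is semiprime, then $k\bbra G$ is prime.
\item[(c)] If $G$ has an open normal pro-$p$ subgroup $N$ with $k\bbra N$ prime, then every nonzero annihilator ideal of $k\bbra G$ meets $k\bbra H$ nontrivially, for a closed normal subgroup $H$ in which $H\cap N$ is central.
\end{enumerate}

Part (a) adapts Passman's trace argument for groups without $p$-torsion \cite{Pas62}. The nontrivial finite quotients of $G$ all have $p$-torsion. However, by compactness, the elements of a given order in a sufficiently large finite quotient lie in the image of any prescribed open normal subgroup $U$. Since $k\bbra U$ is local, a nonzero ideal contains, for suitable $U$, an element whose component in $k\bbra U$ is \emph{exactly} $1$. The trace of a $p$-power of this element does not see the unwanted torsion.

Part (b) uses the classical fact that annihilator ideals in a semiprime ring are stable under derivations. We apply it to the derivations attached to the homomorphisms $G\to\F_p$. Such derivations also underlie Ardakov's study of controlling subgroups \cite{Ard}.

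For part (c) we view $k\bbra G$ as a crossed product over the prime ring $k\bbra U$, for \emph{every} open normal subgroup $U\subset N$ of $G$. The theory of X-inner automorphisms of Montgomery--Passman \cite{MP} and Lorenz--Passman \cite{LP} provides a subgroup $D_U\supset U$ which controls annihilator ideals, together with a twisted group algebra of $D_U/U$. We cannot compute $D_U$. But the primeness of $k\bbra N$ forces the part of this algebra lying over $N$ to be a purely inseparable field extension. Such an extension has no automorphisms, which gives $[D_U,D_U\cap N]\subset U$. We then take $H:=\bigcap_U D_U$.

If $N$ is torsion-free, the torsion elements of $H$ form a finite normal subgroup of $G$. Theorem~\ref{thm:B} follows by applying (a) and (b) to $H$.

\subsection{Notation and preliminaries}

Ideals are two-sided unless stated otherwise, and they are not assumed to be closed. A one-sided ideal is \emph{nil} if all its elements are nilpotent. An \emph{annihilator ideal} is the left annihilator or the right annihilator of an ideal; it is again an ideal.

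Let $G$ be a profinite group. We give $k\bbra G$ the inverse limit topology, with each $k[G/U]$ discrete. It is a topological ring, so annihilator ideals are closed. It is linearly compact over $k$: a family of nonempty closed affine subspaces which is filtered downwards has nonempty intersection. If $H\subset G$ is a closed subgroup, then $k\bbra H$ is the closed subring of those elements whose image in every $k[G/U]$ lies in $k[HU/U]$. The map $g\mapsto g^{-1}$ extends to an anti-automorphism of $k\bbra G$.

Let $U$ be an open normal subgroup of $G$. Then
\[
k\bbra G=\bigoplus_{x\in G/U}k\bbra U\,x .
\]
We call the components of $a\in k\bbra G$ in this decomposition its \emph{$U$-components}. We denote by $a(U)\in k$ the coefficient of the identity in the image of $a$ in $k[G/U]$. It is the augmentation of the $U$-component of $a$ lying in $k\bbra U$. If $U$ is pro-$p$, then every element of $k\bbra U$ with nonzero augmentation is a unit. A subspace of $k\bbra G$ is \emph{$U$-graded} if it contains the $U$-components of all its elements. A $U$-graded right ideal $I$ is generated by $I\cap k\bbra U$. A subspace which is $U$-graded and $V$-graded is $(U\cap V)$-graded.

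\begin{lem}\label{lem:anchor}
Let $I$ be a nonzero right ideal of $k\bbra G$.
\begin{enumerate}
\item[(i)] For every sufficiently small open normal subgroup $U$ there is $a\in I$ with $a(U)=1$.
\item[(ii)] Let $U$ be as in {\rm(i)}. If $I$ is $D$-graded for an open normal subgroup $D$, then there is $a\in I\cap k\bbra D$ with $a(U)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For small $U$ the image of $I$ in $k[G/U]$ is a nonzero right ideal. Translate and rescale a nonzero element of it.

(ii) Take $a$ as in (i). One of its $D$-components $a'\in I\cap k\bbra Dx$ satisfies $a'(U)\ne0$. Then the coset $Dx$ contains some $u\in U$. The element $a'u^{-1}$ lies in $I\cap k\bbra D$, and $(a'u^{-1})(U)=a'(U)$. It remains to rescale.
\end{proof}

\begin{lem}\label{lem:open}
Let $U$ be an open normal subgroup of $G$. If $k\bbra G$ is semiprime, so is $k\bbra U$.
\end{lem}

\begin{proof}
A nilpotent ideal of $k\bbra U$ has finitely many $G$-conjugates, so their sum $\fa$ is nilpotent. Then $\fa\,k\bbra G=k\bbra G\,\fa$ is a nilpotent ideal of $k\bbra G$, whence $\fa=0$.
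\end{proof}

\section{Nil ideals}\label{sec:nil}

We show that the uniqueness of certain $p$-power roots in $G$ rules out nil ideals in $k\bbra G$. The starting point is a classical observation going back to Brauer.

\begin{lem}\label{lem:brauer}
Let $\Gamma$ be a finite group, $q$ a power of $p$, and $a=\sum_\gamma a_\gamma\gamma\in k[\Gamma]$ an element with $a^q=0$. Then for every conjugacy class $\cK$ of $\Gamma$ we have
\[
\sum_{\gamma\,:\,\gamma^q\in\cK}a_\gamma=0 .
\]
\end{lem}

\begin{proof}
In any algebra of characteristic $p$, the $q$-th power map is additive modulo the subspace spanned by the elements $bc-cb$ \cite[Lemma~2.3.1]{Pas77}. Hence $a^q\equiv\sum_\gamma a_\gamma^q\gamma^q$ modulo this subspace. The linear form which sums the coefficients over $\cK$ vanishes on it. We obtain $\sum_{\gamma^q\in\cK}a_\gamma^q=0$, and this is the $q$-th power of the sum in the statement.
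\end{proof}

\begin{prop}\label{prop:nil}
Let $G$ be a profinite group with an open pro-$p$ subgroup. Assume that every open subgroup of $G$ contains an element $h$ with the following property:
\begin{equation}\label{eq:roots}
\text{if $x\in G$ and $x^q=h^q$ for some power $q$ of $p$, then $x=h$.}
\end{equation}
Then $k\bbra G$ has no nonzero nil left or right ideal. In particular, it is semiprime.
\end{prop}

\begin{proof}
Using the anti-automorphism $g\mapsto g^{-1}$, it is enough to treat right ideals. Suppose that $I$ is a nonzero nil right ideal.

\textbf{Step 1.} We normalize an element of $I$. By Lemma~\ref{lem:anchor}(i) there are an open normal pro-$p$ subgroup $U$ and $a\in I$ with $a(U)=1$. The component $a_1$ of $a$ in $k\bbra U$ is a unit. Choose $h\in U$ satisfying \eqref{eq:roots} and replace $a$ by $aa_1^{-1}h\in I$. Right multiplication by $k\bbra U$ preserves each $k\bbra Ux$, so the component of $a$ in $k\bbra U$ is now equal to $h$. Fix a power $q$ of $p$ with $a^q=0$.

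\textbf{Step 2.} We pass to a finite quotient. The set $X:=\{x^q:x\in G\setminus U\}$ is compact and stable under conjugation. By \eqref{eq:roots} it does not contain $h^q$. Hence there is an open normal subgroup $V\subset U$ of $G$ such that $h^q\notin XV$.

Let $\Gamma:=G/V$ and let $\cK\subset\Gamma$ be the conjugacy class of $h^qV$. As $XV$ is stable under conjugation, every $\gamma\in\Gamma$ with $\gamma^q\in\cK$ lies in $U/V$. By Step~1, the image of $a$ in $k[\Gamma]$ has coefficient $1$ at $hV$ and coefficient $0$ at all other elements of $U/V$. So the sum in Lemma~\ref{lem:brauer} is equal to $1$, a contradiction.
\end{proof}

\begin{cor}\label{cor:nil}
The conclusion of Proposition~\ref{prop:nil} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $G$ has an open pro-$p$ subgroup and no element of order $p$;
\item[(ii)] $G$ is pro-$p$, and there is $g\in G$ such that $C_G(g)$ is torsion-free and equal to $C_G(g^{p^r})$ for all $r\ge0$.
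\end{enumerate}
\end{cor}

\begin{proof}
In case (i) take $h=1$. In case (ii), any open subgroup contains $h:=g^{p^r}$ for large $r$. If $x^q=h^q$, then $x\in C_G(h^q)=C_G(g)$. So $x$ commutes with $h$, and $xh^{-1}$ is an element of $C_G(g)$ with trivial $q$-th power. Therefore $x=h$.
\end{proof}

\section{From semiprime to prime}\label{sec:prime}

In this section $G$ is an arbitrary pro-$p$ group. We prove Theorems~\ref{thm:A} and~\ref{thm:C}.

\begin{lem}\label{lem:der}
Assume that $k\bbra G$ is semiprime and let $M$ be an open normal subgroup of index $p$. Then every annihilator ideal of $k\bbra G$ is $M$-graded.
\end{lem}

\begin{proof}
Choose a homomorphism $\lambda:G\to\F_p\subset k$ with kernel $M$. Let $\partial$ be the linear endomorphism of $k\bbra G$ which acts on $k\bbra Mx$ as the scalar $\lambda(x)$. It is a derivation. The projections onto the $M$-components are polynomials in $\partial$, so it suffices to prove that annihilator ideals are $\partial$-stable.

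Let $I$ be the left annihilator of an ideal $J$. The ideal $I\cap J$ has square zero, so it vanishes. For $a\in I$ and $b\in J$, applying $\partial$ to $ab=0$ gives
\[
\partial(a)\,b=-a\,\partial(b)\in J\cap I=0 .
\]
Thus $\partial(a)\in I$. Right annihilators are treated in the same way.
\end{proof}

\begin{thm}\label{thm:sp}
If $k\bbra G$ is semiprime, then it is prime.
\end{thm}

\begin{proof}
Let $I,J$ be ideals with $IJ=0$, and let $U$ be an open normal subgroup. We claim that $I$ or $J$ has zero image in $k[G/U]$. This suffices, since two nonzero ideals both have nonzero image when $U$ is small.

We prove the claim, for all pro-$p$ groups with semiprime completed group algebra, by induction on $[G:U]$. If $U=G$, it holds because $k$ is a field. Otherwise choose an open normal subgroup $M\supset U$ of index $p$. Replace $I$ by the left annihilator of $J$, and then $J$ by the right annihilator of $I$. This enlarges both ideals and preserves the relation $IJ=0$. By Lemma~\ref{lem:der}, $I$ and $J$ are now generated by $I\cap k\bbra M$ and $J\cap k\bbra M$. These are ideals of $k\bbra M$ with product zero, and $k\bbra M$ is semiprime by Lemma~\ref{lem:open}. By induction one of them has zero image in $k[M/U]$, and the claim follows.
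\end{proof}

Combining this with Corollary~\ref{cor:nil} we obtain:

\begin{cor}\label{cor:tf}
Assume that $G$ is torsion-free or, more generally, satisfies the hypothesis of Corollary~\ref{cor:nil}{\rm(ii)}. Then $k\bbra G$ is prime and has no nonzero nil one-sided ideal.
\end{cor}

\begin{rem}
The second hypothesis is satisfied by many groups without a torsion-free open subgroup. For the kernel of $\GL_n(\F_p\bbra t)\to\GL_n(\F_p)$, one can take for $g$ a diagonal matrix with distinct entries. For $G=M\rtimes\Z_p$, where $M$ is any pro-$p$ group in which no open subgroup of $\Z_p$ has a nontrivial fixed point, one can take a generator of $\Z_p$.
\end{rem}

\section{Annihilator ideals in finite extensions}\label{sec:ext}

Throughout this section $G$ is a profinite group and $N$ is an open normal pro-$p$ subgroup such that $k\bbra N$ is prime. We put $R:=k\bbra G$. Our aim is the following control theorem.

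\begin{thm}\label{thm:control}
There is a closed normal subgroup $H$ of $G$ with the following properties:
\begin{enumerate}
\item[(i)] $H\cap N$ is central in $H$;
\item[(ii)] if $I\neq0$ is an intersection of annihilator ideals of $R$, then $I\cap k\bbra H\ne0$.
\end{enumerate}
\end{thm}

In \S\S~\ref{sec:E} and~\ref{sec:D} we fix an open normal subgroup $U$ of $G$ contained in $N$, and we put $S:=k\bbra U$. By Lemma~\ref{lem:open} and Theorem~\ref{thm:sp}, the ring $S$ is prime.

\subsection{A twisted group algebra}\label{sec:E}

The construction below is standard in the theory of crossed products over prime rings, cf.\ \cite{MP} and \cite[\S\S~10, 12]{Pas89}. We include the proofs, since the form we need is elementary.

Let $\cF$ be the set of nonzero ideals of $S$ which are stable under conjugation by $G$. As $S$ is prime, $\cF$ is closed under products. Every nonzero ideal of $S$ contains a member of $\cF$, namely the intersection of its finitely many conjugates. For $\fa\in\cF$ we have $\fa R=R\fa$, and $\fa R\cong\fa\otimes_SR$ because $R$ is free over $S$. Looking at $U$-components and using that $S$ is prime, we see that for $r\in R$,
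\begin{equation}\label{eq:faithful}
\fa r=0\ \text{ or }\ r\fa=0\quad\Longrightarrow\quad r=0 .
\end{equation}

Consider the Martindale-type ring of quotients
\[
Q:=\varinjlim_{\fa\in\cF}\Hom_R(\fa R,R),
\]
formed with homomorphisms of right $R$-modules. Its product is composition: if $f$ is defined on $\fa R$ and $f'$ on $\fb R$, then $f\circ f'$ is defined on $\fb\fa R$. By \eqref{eq:faithful}, left multiplication embeds $R$ as a subring of $Q$. If $e\in Q$ is represented by $f:\fa R\to R$, then $er=f(r)$ in $Q$ for all $r\in\fa R$. In particular $e\fa\subset R$, and
\begin{equation}\label{eq:dense}
e\fb=0\ \text{ for some nonzero ideal $\fb$ of $S$}\quad\Longrightarrow\quad e=0 .
\end{equation}

Let $E$ be the centralizer of $S$ in $Q$. For $x\in G$ put
\[
E_x:=\{e\in E:\ e\fa\subset Sx\ \text{ for some }\fa\in\cF\}.
\]
This depends only on the coset $xU$. Let $\fa\in\cF$ and let $f:\fa\to Sx$ be a homomorphism of $S$-bimodules. It extends to a map $\fa R\to R$ which is right $R$-linear and left $S$-linear. Hence
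\begin{equation}\label{eq:bimod}
\text{there is $e\in E_x$ such that $f(a)=ea$ for all $a\in\fa$.}
\end{equation}

\begin{lem}\label{lem:E}
\begin{enumerate}
\item[(i)] We have $E=\bigoplus_{x\in G/U}E_x$ and $E_xE_y\subset E_{xy}$.
\item[(ii)] The subring $C:=E_1$ is central in $E$.
\item[(iii)] Every nonzero element of $E_x$ has a two-sided inverse in $E_{x^{-1}}$.
\item[(iv)] We have $gE_xg^{-1}=E_{gxg^{-1}}$ for all $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $e\in E$ and choose $\fa\in\cF$ with $e\fa\subset R$. Then $a\mapsto ea$ is a bimodule map $\fa\to R$. By \eqref{eq:bimod} its $U$-components are given by elements $e_x\in E_x$. By \eqref{eq:dense} we have $e=\sum_xe_x$, and this decomposition is unique. Next, suppose that $e,e'\in E$ satisfy $e\fa\subset Sx$ and $e'\fa\subset Sy$. For $a,b\in\fa$ we have $ee'ab=(ea)(e'b)\in Sxy$, so $ee'\in E_{xy}$.

(ii) Let $c\in E$ with $c\fa\subset S$, and let $e\in E$. For $a\in\fa$, both $a$ and $ca$ lie in $S$, so they commute with $e$. Thus $cea=cae=eca$. By \eqref{eq:dense}, $ce=ec$.

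(iii) Let $e\in E_x$ be nonzero, with $e\fa\subset Sx$. The kernel of the bimodule map $\fa\to Sx$, $a\mapsto ea$, is an ideal of $S$, so it vanishes by \eqref{eq:dense}. The image is a nonzero sub-bimodule of $Sx$, so it is of the form $\fb x$ for a nonzero ideal $\fb$ of $S$. Hence for every $b\in\fb$ there is a unique $f'(b)\in\fa x^{-1}$ with $ef'(b)=b$. By uniqueness, $f':\fb\to Sx^{-1}$ is a bimodule map. Restrict it to a member of $\cF$ and apply \eqref{eq:bimod}. We obtain $e'\in E_{x^{-1}}$, and $ee'=1$ by \eqref{eq:dense}. The same argument shows that $e'$ has a right inverse, so $e'e=1$.

(iv) This holds because $g$ normalizes $S$ and every member of $\cF$.
\end{proof}

It follows that $C$ is a field and that
\[
D_U:=\{x\in G: E_x\ne0\}
\]
is a normal subgroup of $G$ containing $U$. Moreover $\dim_CE_x=1$ for $x\in D_U$, so $E$ is a twisted group algebra of $D_U/U$ over $C$. In the usual terminology, $D_U$ consists of the elements acting on $S$ by X-inner automorphisms.

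\subsection{Two properties of the subgroup $D_U$}\label{sec:D}

We first check that $D_U$ controls annihilator ideals.

\begin{prop}\label{prop:graded}
Every annihilator ideal of $R$ is $D_U$-graded.
\end{prop}

\begin{proof}
Write $D:=D_U$. The anti-automorphism $g\mapsto g^{-1}$ exchanges left and right annihilators and preserves the class of $D$-graded subspaces. So it is enough to consider the left annihilator $I$ of an ideal $J$. By \eqref{eq:faithful}, for $r\in R$ and $\fa\in\cF$ we have
\begin{equation}\label{eq:sat}
\fa r\subset I\quad\Longrightarrow\quad r\in I .
\end{equation}

\textbf{Step 1.} We construct elements of $I$ supported on a single coset of $D$. For $Y\subset G/U$ put $R_Y:=\bigoplus_{y\in Y}Sy$, and choose $Y$ maximal such that $I\cap R_Y=0$. For $x\notin Y$, the $S$-bimodule $I\cap(Sx\oplus R_Y)$ is nonzero and projects injectively to $Sx$. Its image is $\fa_xx$ for a nonzero ideal $\fa_x$ of $S$. Choose $\fa\in\cF$ contained in all the $\fa_x$. We get bimodule maps $f_{x,y}:\fa x\to Sy$, for $x\notin Y$ and $y\in Y$, such that
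\[
\widetilde m:=m+\sum_{y\in Y}f_{x,y}(m)\in I\qquad\text{for all }m\in\fa x .
\]
Now $a\mapsto f_{x,y}(ax)x^{-1}$ is a bimodule map $\fa\to Syx^{-1}$. By \eqref{eq:bimod} it is zero unless $yx^{-1}\in D$. Therefore $\widetilde m\in I\cap k\bbra Dx$.

\textbf{Step 2.} Let $r\in I$ and $a\in\fa$. The $U$-component $m_x$ of $ar$ in $Sx$ lies in $\fa x$, and
\[
ar-\sum_{x\notin Y}\widetilde{m_x}\ \in\ I\cap R_Y=0 .
\]
By Step~1, all $D$-components of $ar$ lie in $I$. These are the elements $ar'$, where $r'$ runs over the $D$-components of $r$. Since $a\in\fa$ was arbitrary, \eqref{eq:sat} gives $r'\in I$.
\end{proof}

So far we have only used that $S$ is prime. The next result uses the larger ring $k\bbra N$.

\begin{prop}\label{prop:comm}
We have $[D_U,\,D_U\cap N]\subset U$.
\end{prop}

\begin{proof}
Let $P:=(D_U\cap N)/U$, a finite $p$-group, and let $E':=\bigoplus_{y\in P}E_y$. By Lemma~\ref{lem:E}, $E'$ is a twisted group algebra of $P$ over the central subfield $C$, and it is stable under conjugation by $G$.

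\textbf{Step 1.} We show that $E'$ is a purely inseparable field extension of $C$. Let $\overline C$ be an algebraic closure of $C$. As $\overline C^\times$ is uniquely $p$-divisible, we have $H^2(P,\overline C^\times)=0$. Therefore
\[
E'\otimes_C\overline C\cong\overline C[P].
\]
This is a local ring with nilpotent maximal ideal and residue field $\overline C$. So there is exactly one $C$-algebra homomorphism $\varphi:E'\to\overline C$, and its kernel $\fr$ is a nilpotent ideal. Since $\fr$ is the set of all nilpotent elements of $E'$, it is stable under conjugation by $G$.

As $\fr$ commutes with $S$ and is normalized by $N$, we have $\fr\,k\bbra N=k\bbra N\,\fr$ inside $Q$. It follows that $(\fr\,k\bbra N)\cap k\bbra N$ is a nilpotent ideal of $k\bbra N$, so it is zero. For $e\in\fr$ there is $\fa\in\cF$ with $e\fa\subset k\bbra N$, by the definition of $E'$. Then $e\fa=0$, and $e=0$ by \eqref{eq:dense}. Thus $\varphi$ is injective, which proves the assertion.

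\textbf{Step 2.} Let $x\in D_U$ and let $e\in E_x$ be nonzero. By Lemma~\ref{lem:E}, conjugation by $e$ is $C$-linear and maps $E_y$ onto $E_{xyx^{-1}}$. As $D_U\cap N$ is normal in $G$, it restricts to a $C$-algebra automorphism of $E'$. By Step~1 this automorphism is the identity. Hence $E_{xyx^{-1}}=E_y\neq0$ for all $y\in D_U\cap N$, which means that $xyx^{-1}\in yU$.
\end{proof}

\subsection{Passage to the limit}

We now let $U$ vary.

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Let $H:=\bigcap_UD_U$, where $U$ runs over the open normal subgroups of $G$ contained in $N$. This is a closed normal subgroup of $G$. Proposition~\ref{prop:comm} gives $[H,H\cap N]\subset U$ for all such $U$, which proves (i).

For (ii), let $\mathcal D$ be the set of finite intersections of subgroups of the form $D_U$. The ideal $I$ is closed. By Proposition~\ref{prop:graded} it is $D$-graded for every $D\in\mathcal D$. Fix an open normal subgroup $U_0$ as in Lemma~\ref{lem:anchor}(i). By part (ii) of that lemma, the closed affine subspaces
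\[
\{a\in I\cap k\bbra D:\ a(U_0)=1\},\qquad D\in\mathcal D,
\]
are nonempty. They are filtered downwards, so by linear compactness they have a common element $a$. It is nonzero, as $a(U_0)=1$.

For every open normal subgroup $V$ of $G$ there is, by compactness, some $D\in\mathcal D$ contained in $HV$. So the image of $a$ in $k[G/V]$ lies in $k[HV/V]$. Hence $a\in I\cap k\bbra H$.
\end{proof}

\section{The virtually torsion-free case}\label{sec:main}

We combine the results of the previous three sections.

\begin{thm}\label{thm:main}
Let $G$ be a profinite group having an open subgroup which is pro-$p$ and torsion-free.
\begin{enumerate}
\item[(i)] $k\bbra G$ is prime if and only if $G$ has no nontrivial finite normal subgroup.
\item[(ii)] $k\bbra G$ is semiprime if and only if $G$ has no finite normal subgroup of order divisible by $p$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step 1.} The conditions are necessary. Let $F\ne1$ be a finite normal subgroup and put $z:=\sum_{f\in F}f$. This is a nonzero central element of $k\bbra G$. It kills $f-1$ for every $f\in F$, so $k\bbra G$ is not prime. If $p$ divides $|F|$, then $z^2=|F|\,z=0$, so $k\bbra G$ is not semiprime.

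\textbf{Step 2.} We describe the controlling subgroup. Choose an open normal subgroup $N$ of $G$ which is pro-$p$ and torsion-free. By Corollary~\ref{cor:tf}, $k\bbra N$ is prime. Let $H$ be the subgroup given by Theorem~\ref{thm:control}. Its center has finite index, so its commutator subgroup is finite by Schur's theorem. Consequently the torsion elements of $H$ form a subgroup $T$ containing $[H,H]$. This subgroup is normal in $G$, and it is finite because $T\cap N=1$.

\textbf{Step 3.} We prove (i). If $G$ has no nontrivial finite normal subgroup, then $T=1$, so $H$ is abelian and torsion-free. The prime-to-$p$ part of $H$ meets $N$ trivially, so it is finite, hence trivial. Thus $H$ is pro-$p$. By Corollary~\ref{cor:tf} the commutative ring $k\bbra H$ is prime, that is, a domain.

Suppose that $IJ=0$ for nonzero ideals $I,J$ of $k\bbra G$. As in the proof of Theorem~\ref{thm:sp}, we may enlarge them to annihilator ideals. By Theorem~\ref{thm:control}(ii), each of them contains a nonzero element of $k\bbra H$. The product of these two elements is zero, a contradiction.

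\textbf{Step 4.} We prove (ii). If $G$ has no finite normal subgroup of order divisible by $p$, then $|T|$ is prime to $p$, so $H$ has no element of order $p$. By Corollary~\ref{cor:nil}(i), $k\bbra H$ is semiprime.

If $k\bbra G$ is not semiprime, it has a nonzero ideal $I$ with $I^2=0$. Let $J$ be the right annihilator of $I$ and let $I'$ be the left annihilator of $J$. Then $I'\cap J$ contains $I$ and has square zero. By Theorem~\ref{thm:control}(ii), $I'\cap J\cap k\bbra H$ is a nonzero ideal of $k\bbra H$ of square zero, a contradiction.
\end{proof}

Finally, we pass to integral coefficients. For a complete discrete valuation ring $\cO$ with residue field $k$, put $\cO\bbra G:=\varprojlim_U\cO[G/U]$.

\begin{cor}\label{cor:O}
Let $G$ be as in Theorem~\ref{thm:main}. Then $\cO\bbra G$ is prime if and only if $G$ has no nontrivial finite normal subgroup.
\end{cor}

\begin{proof}
Necessity is proved as in Step~1 above. Conversely, assume that $G$ has no nontrivial finite normal subgroup, and suppose that $a\,\cO\bbra G\,b=0$ with $a,b\ne0$. Let $\varpi$ be a uniformizer of $\cO$. The ring $\cO\bbra G$ is $\varpi$-torsion-free and $\varpi$-adically separated, and the kernel of $\cO\bbra G\to k\bbra G$ is $\varpi\,\cO\bbra G$. After dividing $a$ and $b$ by powers of $\varpi$, we may therefore assume that their images $\overline a,\overline b$ in $k\bbra G$ are nonzero. We have $\overline a\,g\,\overline b=0$ for all $g\in G$, hence $\overline a\,k\bbra G\,\overline b=0$ by continuity. This contradicts Theorem~\ref{thm:main}(i).
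\end{proof}

\end{document}
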